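# Beating meet-in-the-middle for odd k-SUM and exact-weight subgraphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abboud and Lewi proved lower bounds for exact-weight subgraph problems, assuming that $k$-SUM needs time $n^{\lceil k/2\rceil-o(1)}$. They matched several of these bounds with a separator algorithm. We show that their hypothesis is false for every odd $k$. We also beat the separator algorithm by a polynomial factor on a class of patterns that includes odd matchings, odd stars and odd cycles. In particular, an exact-weight 5-cycle can be detected in time $O(n^{4-\varepsilon})$, the bound sought in their first open question. Finally, we strengthen their hardness theorem. Assuming only the even cases of the hypothesis, the exponent of the 5-cycle lies in $[25/8,\,4)$.

## 1. Previous and new results

In **$k$-SUM** we are given $k$ lists of $n$ integers and ask whether one can choose an element of each list with sum zero.

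For a fixed graph $H$ without isolated vertices, an instance of **Exact-$H$** has a part of $n$ host vertices for each vertex of $H$. Every pair of host vertices whose parts are adjacent in $H$ has an integer weight. We ask whether one can choose a vertex of each part with total weight zero. Missing edges are simulated by very large weights. Abboud and Lewi [AL] show that this is equivalent, up to polylogarithmic factors, to their problem Exact-Weight-$H$.

We use a randomized word RAM and integers of $O(\log n)$ bits. Longer integers are handled as usual, by reducing modulo a random prime and trying the constantly many possible targets. Let $s_k$ and $e(H)$ be the infima of the exponents of algorithms for the two problems. The notation $\tilde O$ hides polylogarithmic factors.

### Previous results

Meet-in-the-middle gives $s_k\le\lceil k/2\rceil$, and the $k$-SUM conjecture asserts equality. A *separator* of $H$ is a partition $(S,A,B)$ of $V(H)$ with no edge between $A$ and $B$. Abboud and Lewi prove the following.

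* **Hardness.** Suppose $s_k=\lceil k/2\rceil$. Then every $k$-vertex graph, and the $(k-1)$-vertex path, has exponent at least $\lceil k/2\rceil$. The $k$-edge matching has exponent at least $2\lceil k/2\rceil$. The $k$-edge star has exponent at least $\frac{k}{k-1}\lceil k/2\rceil$.
* **Algorithm.** $e(H)\le |S|+\max(|A|,|B|)$ for every separator.

For years the only general speedups for $k$-SUM were polylogarithmic, as in [BDP]. The strongest later result I know is a 2026 preprint of Alman and Vassilevska Williams [AV], which gives polynomial speedups for 3-SUM, Exact Triangle and exact-weight cliques. These carry over to patterns that reduce tightly to those problems, such as the 3-star and the 3-matching. To my knowledge, it leaves open $k$-SUM for every $k\ge4$, as well as the 5-cycle.

I cite the literature from memory and could not search for very recent follow-ups. The one lemma I need from [AV] is proved in full below.

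### New results

**Theorem 1.** For every odd $k\ge3$ there is $\varepsilon_k>0$ such that $k$-SUM can be solved in randomized time $O(n^{\lceil k/2\rceil-\varepsilon_k})$.

The case $k=3$ is due to [AV]. The new cases are all odd $k\ge5$.

**Theorem 2.** Let $(S,A,B)$ be a separator of $H$ with $|A|>|B|$ and $|A|\ge2$. Suppose that

* (a) $H[A]$ is disconnected, or
* (b) $|S|\ge2$ and some vertex of $S$ has at most one neighbour in $A$.

Then $e(H)<|S|+|A|$.

**Theorem 3.** Let $H$ have $k\ge3$ vertices.

* (a) If $H$ has a Hamiltonian cycle, then $e(H)\ge\frac{k}{k-1}s_k$.
* (b) If $H$ is connected, then $e(H)\ge\frac{k-1}{k-2}s_{k-1}$.

For Hamiltonian patterns, part (a) improves the general reduction of [AL] by a factor $k/(k-1)$ in the exponent. Part (b) extends their bound for stars to all connected graphs.

Call the statement "$s_k=k/2$ for all even $k$" the *even conjecture*. Pairing up lists shows $s_{2k}\le2s_k$, so the even conjecture implies $s_k\ge k/2$ for every $k$. Theorem 3 then gives
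$$e(H)\ge\frac{k+1}2+\frac1{2(k-1)}\quad(H\text{ Hamiltonian}),\qquad e(H)\ge\frac k2+\frac1{2(k-2)}\quad(H\text{ connected}).$$

For every odd $k\ge5$, the exponents compare as follows.

| Problem | Previously | This paper |
|---|---|---|
| $k$-SUM | $\le (k+1)/2$, conjectured tight | $<(k+1)/2$ |
| $k$-edge matching | $\le k+1$, conditionally tight | $<k+1$ |
| $k$-edge star | $\le (k+3)/2$ | $<(k+3)/2$ |
| $k$-cycle | $\le (k+3)/2$ | $<(k+3)/2$ |
| $k$-cycle, under the even conjecture | $\ge (k+1)/2$ | $\ge\frac{k+1}2+\frac1{2(k-1)}$ |

### The idea

We want to test membership in a sumset $X+Y$ without spending time $|X||Y|$. Split each set into $N$ pieces and hash into a group of size $P\approx|X||Y|/N^2$. Computing all $N^2$ convolutions by FFT would cost about $N^2P$, which gains nothing.

However, the inverse Fourier matrix of a suitable group is a sparse matrix plus a low-rank matrix. We evaluate the sparse part only when a query arrives. We precompute the low-rank part for all $N^2$ pairs together, using rectangular matrix multiplication. This takes polynomially less than $N^2P$ time.

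## 2. Algebraic tools

In Sections 2 and 3, $\mathbb F=\mathbb F_p$ for a sufficiently large prime $p$ of $O(\log N)$ bits. We use the following published result as a black box.

**Rectangular multiplication** (Coppersmith [C]). For every fixed $\sigma>0$, an $N\times D$ matrix and a $D\times N$ matrix with $D\le N^{0.1}$ can be multiplied in $O(N^{2+\sigma})$ arithmetic operations. The algorithm uses finitely many rational constants, so it works in $\mathbb F$.

The next two lemmas are known, and we include proofs for completeness. The first is the non-rigidity of Kronecker powers [AW, A, K]. The factorization argument follows ideas of Alman and Kivva.

**Lemma 4.** For every integer $b\ge2$ and every $\varepsilon>0$ there is $\delta\in(0,1)$ with the following property. Let $V\in\mathbb F^{b\times b}$ be invertible, let $\ell$ be sufficiently large in terms of $b$ and $\varepsilon$, and put $Q=b^\ell$. In $O(Q^3)$ operations we can write
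$$V^{\otimes\ell}=E+LR,$$
where $E$ has at most $Q^\varepsilon$ nonzero entries per row, $L$ is $Q\times r$, $R$ is $r\times Q$, and $r\le Q^{1-\delta}$.

*Proof.* By Gaussian elimination, $V=V_1\cdots V_m$, where $m$ depends only on $b$ and each factor is either diagonal or the identity plus one off-diagonal entry. Choose $\eta\in(0,1/4)$ with $2^{mH_2(2\eta)}\le b^\varepsilon$, where $H_2$ is the binary entropy function.

Call a word in $[b]^\ell$ *balanced* if each symbol occurs between $\ell/b-\eta\ell$ and $\ell/b+\eta\ell$ times. By Hoeffding's inequality, at most $u=2be^{-2\eta^2\ell}Q$ words are unbalanced. Let $E_j$ be $V_j^{\otimes\ell}$ with its unbalanced rows and columns set to zero. Then $V_j^{\otimes\ell}-E_j$ has rank at most $2u$.

Suppose $V_j$ has its off-diagonal entry at $(\alpha,\alpha')$. If $V_j^{\otimes\ell}(x,y)\ne0$, then $y$ arises from $x$ by changing some occurrences of $\alpha$ to $\alpha'$. If both words are balanced, there are at most $2\eta\ell$ changes. So each row of $E_j$ has at most $2^{H_2(2\eta)\ell}$ nonzero entries. This also holds when $V_j$ is diagonal.

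Hence $E=E_1\cdots E_m$ has at most $Q^\varepsilon$ nonzero entries per row. Replacing the factors one at a time shows that $V^{\otimes\ell}-E$ has rank at most $2mu$. For large $\ell$ this is at most $Q^{1-\delta}$, with $\delta=\eta^2/\ln b$. Gaussian elimination finds $L$ and $R$. ∎

The second lemma and its proof idea are due to [AV]. It is needed only for Theorem 2(b).

**Lemma 5.** There is an absolute constant $\beta\in(0,1/20]$ with the following property. If $g\le N^\beta$, then matrices $X\in\mathbb F^{N\times g}$ and $Y\in\mathbb F^{g\times N}$ can be preprocessed in time $\tilde O(N^2/g)$ so that any entry of $XY$ can be computed in time $\tilde O(g^{3/4})$.

*Proof.* Pad $g$ by a constant factor so that $g=4^m$, with $m$ a positive multiple of 8. Put $t=m/8$ and $\lambda=2^{28}m$.

*Schönhage's identity.* Take *outer* variables $x_i,y_j$ for $i,j\in[3]$ and *inner* variables $u_{ij},v_{ij}$ for $i,j\in[2]$. Extend $u$ and $v$ to $3\times3$ arrays by
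$$u_{i3}=0,\quad u_{3j}=-u_{1j}-u_{2j},\qquad v_{3j}=0,\quad v_{i3}=-v_{i1}-v_{i2}.$$
Consider the ten products
$$\Pi_{(i,j)}=(x_i+u_{ij})(y_j+v_{ij})\quad(i,j\in[3]),\qquad \Pi_0=-\Big(\sum_i x_i\Big)\Big(\sum_j y_j\Big).$$
The columns of $u$ and the rows of $v$ sum to zero. Therefore the ten products sum to $\Pi_*:=\sum_{i,j\le2}u_{ij}v_{ij}$.

For a word $w\in([3]^2\cup\{0,*\})^\lambda$, let $\Pi_w=\bigotimes_l\Pi_{w_l}$. This is a bilinear form in two vectors of length $7^\lambda$, whose coordinates are indexed by words of variables. If $w$ has no star, $\Pi_w$ is a product of two linear forms. Otherwise we may *expand* a star, writing $\Pi_w$ as a sum of ten forms with one star fewer.

*Encoding matrix products.* Use input vectors supported on words with exactly $m$ inner variables. For each $m$-set $I\subseteq[\lambda]$, the left coordinates with inner positions $I$ form a $3^{\lambda-m}\times g$ matrix $X_I$. The corresponding right coordinates form a $g\times3^{\lambda-m}$ matrix $Y_I$.

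Let $w$ have stars on $I$ and pairs $(i_l,j_l)$ elsewhere. Then $\Pi_w$ equals the entry of $X_IY_I$ in row $(i_l)_l$ and column $(j_l)_l$. Indeed, the stars force both contributing input words to be inner on $I$. They are therefore outer everywhere else, and the only outer-outer monomial of $\Pi_{(i,j)}$ is $x_iy_j$.

Put $K=\lfloor\binom\lambda m^{1/2}\rfloor$ and $\mu_j=\binom\lambda j9^{\lambda-j}$. Divide the rows of $X$ and the columns of $Y$ into *bands*, each consisting of $K$ blocks of size $3^{\lambda-m}$. Fix distinct $m$-sets $I(a,a')$ for $a,a'\in[K]$. Encode a row band by letting $X_{I(a,a')}$ be its $a$-th block. Encode a column band by letting $Y_{I(a,a')}$ be its $a'$-th block. All other coordinates are zero. A pair of bands accounts for $K^29^{\lambda-m}\ge\mu_m/4$ entries of $XY$, each of the form $\Pi_w$.

*Preprocessing.* For each band, evaluate its linear forms for all $10^\lambda$ star-free words. This takes total time $N\cdot2^{O(\lambda)}=Ng^{O(1)}$. If $\beta$ is small enough, this is $O(N^2/g)$, and padding to whole bands at most doubles $N$. Every star-free $\Pi_w$ now costs one multiplication.

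For each pair of bands, tabulate $\Pi_w$ for all words with at most $m-t$ symbols in $\{0,*\}$. This family is closed under expansion. Processing it by increasing number of stars therefore costs $\tilde O(1)$ per word. For $1\le j\le m$ we have $\mu_{j-1}/\mu_j=9j/(\lambda-j+1)\le2^{-24}$. So the number of words is
$$\sum_{j\le m-t}2^j\mu_j\le 2^m\cdot2\cdot2^{-24t}\mu_m=2\mu_m/g.$$
Over all pairs of bands, the cost is $\tilde O(N^2/g)$.

*Queries.* Expand the $m$ stars of the requested word from left to right. Stop a branch when no star remains or when $t$ stars have been replaced by pairs. Every terminal word is star-free or tabulated. It is determined by which stars became pairs and by the values of those pairs. Hence there are at most $2^m9^t\le g^{3/4}$ terminal words. ∎

## 3. Querying many convolutions

The next lemma is the main new step. It gives access to $N^2P$ convolution values after polynomially less than $N^2P$ work. The length $P$ may be an arbitrarily large fixed power of $N$.

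**Lemma 6.** Fix $b\ge2$, $h\ge1$ and $\varepsilon,\sigma>0$, and let $\delta=\delta(b,\varepsilon)$ be as in Lemma 4. Let $Q=b^\ell$ with $\ell$ sufficiently large, let $G=\mathbb Z_b^{h\ell}$, and put $P=|G|=Q^h$. Assume that $Q\le N^{1/20}$, that $g\le N^\beta$, and that we have a primitive $b$-th root of unity $\omega\in\mathbb F$.

Given functions $f_{iz},f'_{zj}:G\to\mathbb F$ for $i,j\in[N]$ and $z\in[g]$, define
$$Z_{ij}=\sum_{z=1}^g f_{iz}*f'_{zj},$$
where $*$ is convolution on $G$. After preprocessing, any value $Z_{ij}(w)$ can be computed in time $\tilde O(P^\varepsilon(g^{3/4}+Q))$. The preprocessing takes time $O(N^{2+\sigma}PQ^{-\delta})$, plus $\tilde O(N^2P/g)$ if $g>1$.

*Proof.* Compute the Fourier transforms of all input functions, one coordinate of $G$ at a time. This takes time $\tilde O(NgP)$, which is within the bound. We have
$$\widehat Z_{ij}(\xi)=\sum_z\widehat f_{iz}(\xi)\,\widehat {f'}_{zj}(\xi).$$
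We do not compute all these values. If $g=1$, each is available with one multiplication. If $g>1$, we apply the preprocessing of Lemma 5 separately for each $\xi$, in total time $\tilde O(N^2P/g)$. In either case, any one value $\widehat Z_{ij}(\xi)$ is then available in time $\tilde O(g^{3/4})$.

Let $V=(\omega^{-xy}/b)_{x,y\in\mathbb Z_b}$ and $U=V^{\otimes\ell}$. Fourier inversion says $Z_{ij}=U^{\otimes h}\widehat Z_{ij}$. Write $U=E+LR$ by Lemma 4. Telescoping gives
$$U^{\otimes h}=E^{\otimes h}+\sum_{t=1}^hE^{\otimes(t-1)}\otimes LR\otimes U^{\otimes(h-t)}.$$
Let $I$ be the $Q\times Q$ identity, and define tables
$$T^t_{ij}=\big(I^{\otimes(t-1)}\otimes R\otimes U^{\otimes(h-t)}\big)\widehat Z_{ij}.$$
Each table has $rP/Q\le PQ^{-\delta}$ entries, and
$$Z_{ij}=E^{\otimes h}\widehat Z_{ij}+\sum_{t=1}^h\big(E^{\otimes(t-1)}\otimes L\otimes I^{\otimes(h-t)}\big)T^t_{ij}.\tag{1}$$

*Computing the tables.* Fix $t$, and write $\xi=(\xi_1,\dots,\xi_h)$ with each block in $\mathbb Z_b^\ell$. Fix a row $\rho$ of $R$ and all blocks of $\xi$ other than $\xi_t$. The corresponding entry of $(I^{\otimes(t-1)}\otimes R\otimes I^{\otimes(h-t)})\widehat Z_{ij}$ is
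$$\sum_{z,\,\xi_t}\big(R(\rho,\xi_t)\widehat f_{iz}(\xi)\big)\cdot\widehat{f'}_{zj}(\xi).$$
As $(i,j)$ varies, these numbers form the product of an $N\times gQ$ matrix and a $gQ\times N$ matrix. Since $gQ\le N^{0.1}$, this product costs $O(N^{2+\sigma})$. There are $rP/Q\le PQ^{-\delta}$ such products.

It remains to apply $U$ to each of the last $h-t$ blocks. We do so one $\mathbb Z_b$-coordinate at a time, at cost $\tilde O(rP/Q)$ for each pair $(i,j)$. All tables are thus computed within the stated bound.

*Queries.* Evaluate row $w$ of (1). A row of $E^{\otimes h}$ has at most $P^\varepsilon$ nonzero entries, so the first term needs at most $P^\varepsilon$ values of $\widehat Z_{ij}$. Each of the other $h$ terms reads at most $P^\varepsilon Q$ table entries. ∎

## 4. Sumset queries over the integers

To use Lemma 6 we must hash integers into $\mathbb Z_b^d$. The usual analysis of almost-linear hashing [D, BDP] loses a constant factor in each coordinate. That would outweigh our saving, so we need a sharper collision bound.

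For $t\in\mathbb R/\mathbb Z$, put $\langle t\rangle=\lfloor bt\rfloor\bmod b$. Choose independent uniform $\theta_l,\alpha_l,\alpha'_l\in\mathbb R/\mathbb Z$ for $l\in[d]$. Define maps $\mathbb Z\to\mathbb Z_b^d$ by
$$\varphi(x)_l=\langle\theta_lx+\alpha_l\rangle,\qquad\psi(y)_l=\langle\theta_ly+\alpha'_l\rangle,\qquad\chi(c)_l=\langle\theta_lc+\alpha_l+\alpha'_l\rangle.$$
The sum of two floors is the floor of the sum or one less. Hence
$$\varphi(x)+\psi(y)\in\chi(x+y)-\{0,1\}^d.\tag{2}$$

Call an integer pair $(u,v)$ *$J$-exceptional* if $uv\ne0$ and the reduced fraction $u/v$ has numerator and denominator at most $J$ in absolute value.

**Lemma 7.** Suppose $x'+y'\ne x+y$. The probability that $\varphi(x')+\psi(y')=\varphi(x)+\psi(y)$ is at most $(4/b)^d$. If $(x'-x,\,y'-y)$ is not $J$-exceptional, it is at most $(1/b+1/J)^d$.

*Proof.* The coordinates are independent, so consider one of them. Put $u=x'-x$, $v=y'-y$, $t=\theta x+\alpha$ and $t'=\theta y+\alpha'$. Then $\theta,t,t'$ are independent and uniform. A collision means
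$$\langle t+\theta u\rangle+\langle t'+\theta v\rangle=\langle t\rangle+\langle t'\rangle.\tag{3}$$
This forces $\theta(u+v)$ to be within $2/b$ of an integer. Since $u+v\ne0$, that has probability at most $4/b$.

Now let $(u,v)$ be non-exceptional. If one of $u,v$ is zero, then the other is not, and (3) has probability exactly $1/b$.

Otherwise write $u/v=u_0/v_0$ in lowest terms. By symmetry, assume $|v_0|>J$. Replace $\theta$ by $\theta+j/v$, with $j$ uniform in $\{0,\dots,|v|-1\}$. This does not change the distribution. Condition on $\theta,t,t'$. As $j$ varies, only the first term of (3) changes, and its argument is uniform on $|v_0|$ equally spaced points of the circle. Equation (3) requires this argument to lie in one fixed arc of length $1/b$. The probability is at most $1/b+1/|v_0|$. ∎

**Proposition 8.** For all $\kappa\in(0,1]$ and $C\ge1$ there is $\tau>0$ such that the following holds for large $N$. Let $X_{iz},Y_{zj}$, for $i,j\in[N]$ and $z\in[g]$, be sets of $O(\log N)$-bit integers with $|X_{iz}|\le m_1$ and $|Y_{zj}|\le m_2$. Put $M=gm_1m_2$. Assume that

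* $M\le N^C$ and $\max(m_1,m_2)\ge N^\kappa$, and
* either $g=1$ or $N^\kappa\le g\le N^\beta$.

After $O(N^{2-\tau}M)$ preprocessing time, we can answer a query $(i,j,c)$, asking whether
$$c\in\bigcup_z\,(X_{iz}+Y_{zj}),$$
in time $O(g^{3/4}N^\kappa)$. A "yes" is always correct. Each fixed query whose true answer is yes receives "yes" with probability $1-o(1)$.

*Proof.* **Parameters.** Choose constants in the following order:

1. $\varepsilon=\kappa/(4(C+1))$;
2. an integer $b$ with $b^\varepsilon\ge4$;
3. $\delta=\delta(b,\varepsilon)$ from Lemma 4;
4. an integer $h$ with $(C+1)/h\le\min(\kappa/4,\,1/20)$;
5. $\tau=\kappa\delta/(3h)$.

Let $\ell$ be least with $b^{h\ell}\ge MN^\tau$. Put $d=h\ell$, $Q=b^\ell$ and $P=b^d$. Then $P=\Theta(MN^\tau)$ and $N^\kappa\le P\le N^{C+1}$. Consequently,
$$4^d\le P^\varepsilon\le N^{\kappa/4},\qquad Q\le N^{\min(\kappa/4,\,1/20)},\qquad Q^\delta\ge N^{3\tau}.\tag{4}$$
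Since $d=O(\log N)$, there is a constant $J$ with $(1+b/J)^d\le N^{\tau/2}$.

Let $W\ge1$ bound the absolute values of the input integers. Queries with $|c|>2W$ are answered "no". Find a prime $p\equiv1\pmod b$ of $O(\log N)$ bits with $p>16W^2M$, and a primitive $b$-th root of unity modulo $p$. Since $b$ is constant, random sampling finds both in polylogarithmic time with probability $1-o(1)$. If it fails, we answer "no" to every query.

**Preprocessing.** Draw $\varphi,\psi,\chi$. For each of the six pairs of nonnegative integers $(a,a')$ with $a+a'\le2$, apply Lemma 6 with $\sigma=\tau$ to
$$f_{iz}(w)=\sum_{x\in X_{iz}:\ \varphi(x)=w}x^a,\qquad f'_{zj}(w)=\sum_{y\in Y_{zj}:\ \psi(y)=w}y^{a'}.$$
By (4), the main cost is $O(N^{2+\tau}\cdot MN^\tau\cdot N^{-3\tau})=O(N^{2-\tau}M)$. If $g>1$, the additional cost is $\tilde O(N^{2-\kappa+\tau}M)$. This is smaller because $\kappa\ge3\tau$.

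**Queries.** Fix $(i,j,c)$. The *cell* $w\in\mathbb Z_b^d$ consists of the triples $(z,x,y)$ with $x\in X_{iz}$, $y\in Y_{zj}$ and $\varphi(x)+\psi(y)=w$. The six data structures return the sums $\sum x^ay^{a'}$ over any cell, modulo $p$. From these we obtain
$$\sum_{\text{cell }w}1\qquad\text{and}\qquad\sum_{\text{cell }w}(x+y-c)^2 .$$
Both integers lie in $[0,p)$, so we know them exactly. Answer "yes" if, for some $w\in\chi(c)-\{0,1\}^d$, the first is positive and the second is zero. Similar moment tests are used in sparse convolution [BFN].

By (4), a query takes time $\tilde O(2^dP^\varepsilon(g^{3/4}+Q))=O(g^{3/4}N^\kappa)$.

**Correctness.** If we answer "yes", some nonempty cell consists entirely of triples with $x+y=c$. So the answer is correct.

Conversely, fix a triple $(z,x,y)$ with $x+y=c$. By (2), its cell is examined. We answer "yes" unless this cell also contains a triple $(z',x',y')$ with $x'+y'\ne c$.

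There are at most $M$ triples in all. We count those for which $(x'-x,\,y'-y)$ is $J$-exceptional. There are at most $2J^2$ possible ratios. Given $z'$ and the ratio, each of $x',y'$ determines the other. So the count is at most
$$2J^2g\min(m_1,m_2)\le2J^2MN^{-\kappa}.$$
By Lemma 7 and (4), the failure probability is at most
$$\frac MP\Big((1+b/J)^d+2J^2N^{-\kappa}4^d\Big)\le N^{-\tau}\big(N^{\tau/2}+2J^2\big)=o(1).$$

**Precision.** The algorithm uses the random reals truncated to $O(\log N)$ bits. The input and a fixed query involve polynomially many arguments of $\langle\cdot\rangle$, each uniform on the circle. For a large enough constant $C'$, with probability $1-o(1)$ none is within $N^{-C'}$ of a multiple of $1/b$. With sufficiently many bits, truncation then changes none of their hash values. The correctness of "yes" answers does not depend on the hash maps. ∎

## 5. The algorithms

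**Corollary 9 (unbalanced 3-SUM).** Fix integers $a,a'\ge1$. Given sets with $|X|\le n^a$, $|Y|\le n^{a'}$ and $|Z|\le n^{a+a'-1}$, we can decide whether $(X+Y)\cap Z\ne\emptyset$ in time $O(n^{a+a'-\varepsilon})$, for some $\varepsilon>0$ depending only on $a$ and $a'$.

*Proof.* Let $N=\lceil n^{1/4}\rceil$. Split $X$ into $N$ pieces of size at most $m_1=\lceil n^a/N\rceil$, and $Y$ into $N$ pieces of size at most $m_2=\lceil n^{a'}/N\rceil$. Apply Proposition 8 with $g=1$, $\kappa=1$ and $C=4(a+a')$. Preprocessing takes time $O(n^{a+a'-\tau/4})$.

Query every $(i,j,c)\in[N]^2\times Z$. This takes time $O(N^3|Z|)=O(n^{a+a'-1/4})$. There are no false positives. If a solution exists, its query succeeds with probability $1-o(1)$. ∎

**Proof of Theorem 1.** Let $k=2m+1$, with lists $L_1,\dots,L_k$. In time $\tilde O(n^m)$ form
$$X=L_1,\qquad Y=L_2+\dots+L_{m+1},\qquad Z=-(L_{m+2}+\dots+L_k).$$
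Corollary 9 with $a=1$ and $a'=m$ solves the instance in time $O(n^{m+1-\varepsilon})$. ∎

**Proof of Theorem 2(a).** Split $A$ into nonempty sets $A_1,A_2$ with no edge between them. Enumerate the $n^{|S|}$ placements of $S$. For each placement, form three sets:

* $X$ contains the total weight of the edges meeting $A_1$, for each placement of $A_1$.
* $Y$ is defined in the same way for $A_2$.
* $Z$ contains minus the total weight of the edges inside $S\cup B$, for each placement of $B$.

Every edge of $H$ is counted exactly once. So the placement of $S$ extends to a solution exactly when $(X+Y)\cap Z\ne\emptyset$. Since $|B|\le|A_1|+|A_2|-1$, Corollary 9 decides this in time $O(n^{|A|-\varepsilon})$. ∎

**Proof of Theorem 2(b).** Choose $v\in S$ and $a\in A$ such that $v$ has no neighbour in $A\setminus\{a\}$. Choose another vertex $u\in S$. Put $N=n$, $g=\lfloor n^\beta\rfloor$ and $\kappa=\beta/8$. Divide the host part of $a$ into $O(n/g)$ groups of size at most $g$.

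A *round* fixes one group and a placement of $S\setminus\{u,v\}$. There are $O(n^{|S|-1}/g)$ rounds. Within a round, let $i$ and $j$ range over the host vertices for $u$ and $v$, and let $z$ range over the group. Define the following sets.

* $X_{iz}$ contains the total weight of all edges meeting $A$ other than $av$, for each placement of $A\setminus\{a\}$, with $u$ placed at $i$ and $a$ at $z$. None of these edges meets $B\cup\{v\}$, so this is well defined.
* $Y_{zj}$ contains only the weight of the host edge $zj$, or only $0$ if $av\notin E(H)$.

A short group is padded with empty sets. Proposition 8 applies with $m_1=n^{|A|-1}\ge n$, $m_2=1$ and $C=|A|$.

For each $(i,j)$ and each placement of $B$, query $(i,j,c)$, where $-c$ is the total weight of the edges inside $S\cup B$. A zero-weight copy of $H$ exists exactly when some query in some round has true answer yes.

Building the sets and preprocessing take total time
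$$O\big(n^{|S|-1}g^{-1}\cdot n^{2-\tau}\,g\,n^{|A|-1}\big)=O(n^{|S|+|A|-\tau}).$$
The queries take total time
$$O\big(n^{|S|-1}g^{-1}\cdot n^{2+|B|}\,g^{3/4}n^\kappa\big)=O(n^{|S|+|B|+1-\beta/8}).$$
Since $|B|+1\le|A|$, both exponents are below $|S|+|A|$. ∎

**The patterns in the table.** Let $k=2m+1\ge5$.

* For the $k$-edge matching, take $S=\emptyset$ and let $A$ consist of the endpoints of $m+1$ edges. Part (a) gives an exponent below $k+1$.
* For the $k$-edge star, let $S$ be the centre and let $A$ consist of $m+1$ leaves. Part (a) gives an exponent below $(k+3)/2$.
* For the $k$-cycle, let $S$ be two vertices whose removal leaves paths $A$ and $B$ on $m$ and $m-1$ vertices. Part (b) gives an exponent below $(k+3)/2$. In particular, $e(C_5)<4$.

For odd $k\ge7$, part (a) also applies to the disjoint union of three paths on $2$, $m-1$ and $m$ vertices. This $k$-vertex pattern has exponent below $\lceil k/2\rceil$. So for these $k$, the conclusion of the general lower bound in [AL] fails along with its hypothesis.

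## 6. Stronger reductions: proof of Theorem 3

The constructions extend the triangle reduction of [VW] and the path and star reductions of [AL].

Extra edges of $H$ can be given weight zero. So it suffices to treat a cycle or a tree $H$ with $K\ge2$ edges. We reduce $K$-SUM on lists of size $n$ to $O(1)$ instances of Exact-$H$ with parts of size $O(n^{(K-1)/K})$. The reduction runs in time nearly linear in the size of these instances. Since $e(H)\ge2$, this gives $s_K\le\frac{K-1}{K}e(H)$. Part (a) is the case of a cycle with $K=k$, and part (b) is the case of a tree with $K=k-1$.

**Keys.** Index the lists by the edges $f$ of $H$, and remove duplicates within each list. Let $q=\lceil(4Kn)^{1/K}\rceil$. Give each $x\in L_f$ a key in $\mathbb Z_q^K$ whose $l$-th coordinate is
$$\lfloor q(\theta_lx+\alpha_{l,f})\rfloor\bmod q.$$
Here all $\theta_l$ and $\alpha_{l,f}$ are independent and uniform in $[0,1)$. Finite precision is handled as in Proposition 8. Two distinct elements of a list have equal keys with probability $q^{-K}$. Discard every element whose key is not unique in its list. A fixed solution $(x_f)_f$ survives with probability at least $3/4$.

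Since $\sum_fx_f=0$, the $l$-th coordinates of the solution's keys sum to $\lfloor q\sum_f\alpha_{l,f}\rfloor-j_l$ modulo $q$, for some $j_l\in\{0,\dots,K-1\}$. Try all $K^K$ possible sum vectors, each time subtracting the vector from all keys of one fixed list. In one trial, the solution's keys sum to zero.

In both constructions below, every host edge corresponding to $f$ specifies a key. Its weight is the element of $L_f$ with that key. If there is no such element, the edge is missing. Any zero-weight copy of $H$ therefore yields a $K$-SUM solution. It remains to construct parts of size $q^{K-1}$ in which every family of keys $(c_f)_f$ with sum zero is realized by some placement.

**Cycles.** Number the vertices cyclically by $1,\dots,K$. Part $i$ consists of the vectors $y_i\in\mathbb Z_q^K$ whose $i$-th coordinate is zero. The host edge $(y_{i-1},y_i)$ specifies the key $y_i-y_{i-1}$.

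If the keys sum to zero, their partial sums give vectors with the required differences. Translating all these vectors by one common vector makes the $i$-th coordinate of $y_i$ zero for every $i$ simultaneously.

**Trees.** We have $\sum_v(\deg v-1)=K-1$. So we can choose roots $r_1,\dots,r_{K-1}$ such that each vertex $v$ occurs exactly $\deg v-1$ times among them. A host vertex in the part of $v$ consists of:

* residues $y_{v,f}\in\mathbb Z_q$, one for each edge $f$ at $v$, with sum zero;
* a residue $p_{v,l}\in\mathbb Z_q$ for each $l\in[K-1]$ with $r_l\ne v$.

The part has size $q^{\deg v-1}\cdot q^{K-\deg v}=q^{K-1}$.

A host edge corresponding to $f=uv$ specifies the following key. Coordinate $K$ is $y_{u,f}+y_{v,f}$. Coordinate $l<K$ is $p_{w,l}$, where $w$ is the endpoint of $f$ farther from $r_l$.

Let $(c_f)_f$ have sum zero. For each $l<K$, taking the farther endpoint is a bijection from the edges to the vertices other than $r_l$. So the $l$-th coordinates of all keys can be realized.

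For coordinate $K$, let $y_{v,f}$ be the sum of $(c_{f'})_K$ over $f'=f$ and all edges $f'$ beyond $f$ as seen from $v$. The branches at $v$ partition the edges of the tree, so $\sum_{f\ni v}y_{v,f}=0$. For $f=uv$, the sum $y_{u,f}+y_{v,f}$ counts $f$ twice and every other edge once. It therefore equals $(c_f)_K$, as required. ∎

## 7. Limitations

The savings in Theorems 1 and 2 are fixed positive constants in the exponent. They are extremely small, and I have not optimized them. The algorithms are randomized and use the integrality of the weights. They give no improvement for even $k$-SUM, for paths, or for even cycles. The exact exponent of the 5-cycle remains open.
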